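\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{atheorem}{Theorem}
\newtheorem{acorollary}[atheorem]{Corollary}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{df}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\im}{im}

\title{Higher Steenrod operations and the slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
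Lipshitz and Sarkar attached to every stable cohomology operation $\alpha$ a refinement $s_+^\alpha$ of the Rasmussen invariant $s$. We prove that a set of operations has the form $\{\alpha\mid s_+^\alpha(K)\neq s(K)\}$ for some knot $K$ if and only if it is finite and closed under taking left divisors. In particular, each $\Sq^{2^k}$ gives, on some knot, a slice genus bound that no other operation gives. We also prove that every non-zero element of positive degree in the stable homotopy groups of spheres improves Rasmussen's bound on some knot.
\end{abstract}

\maketitle

\section{Introduction}

In 2014, Lipshitz and Sarkar \cite{LS} lifted the Khovanov homology of a link $L$ to a family of finite spectra $\cX^q(L)$, and so made it a module over the Steenrod algebra. In the same year they found a formula for $\Sq^2$ \cite{LS-Sq}, and they turned every stable operation into a lower bound for the smooth slice genus $g_4$ \cite{LS-s}. Their computations showed that $\Sq^1$ and $\Sq^2$ sometimes improve the bound given by the Rasmussen invariant \cite{Ras} over $\bF_2$.

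Later, together with Lawson, they found links with non-trivial $\Sq^n$ for every $n$ \cite{LLS}, and Cantero Mor\'an \cite{CM} gave cochain formulas for higher squares in terms of the Burnside category (see \cite{Raj} for a comparison in degree two). The four-dimensional applications that we know of in the literature, however, use only operations of degree one and two. In a recent one, Grlj \cite{Grlj} combines $\Sq^2$ with an operator of Sano \cite{Sano} to reprove that the Conway knot is not slice, and asks whether higher operations give more obstructions. This leads to the following question:
\begin{quotation}
\emph{How much of the Steenrod algebra, and how much of stable homotopy theory, is relevant to the slice genus?}
\end{quotation}

\subsection*{Refined Rasmussen invariants}
By an \emph{operation} we mean a non-zero homogeneous element of positive degree in the mod $p$ Steenrod algebra, for some prime $p$. An operation $\alpha$ is a \emph{left divisor} of an operation $\beta$ if $\beta=\alpha\gamma$ for some $\gamma$ in the same Steenrod algebra.

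Let $\cC$ be the Bar-Natan complex of a knot $K$ over $\bF_p$, with its quantum filtration $\cF_q$. An operation $\alpha$ of degree $n$ gives a diagram
\[
\Kh^{-n,q}(K;\bF_p)\xrightarrow{\ \alpha\ }\Kh^{0,q}(K;\bF_p)\xleftarrow{\ \pi\ }H^0(\cF_q)\xrightarrow{\ \iota\ }H^0(\cC)\cong\bF_p^2 .
\]
Put $W_q=\iota(\pi^{-1}(\im\alpha))$ for odd $q$. The invariants of \cite{LS-s} are
\[
r_+^\alpha(K)=1+\max\{q\mid W_q\neq0\},\qquad s_+^\alpha(K)=3+\max\{q\mid W_q=H^0(\cC)\},
\]
together with $r_-^\alpha(K)=-r_+^\alpha(\overline K)$ and $s_-^\alpha(K)=-s_+^\alpha(\overline K)$, where $\overline K$ is the mirror of $K$. If $s=s(K;\bF_p)$, the first two lie in $\{s,s+2\}$ and the last two in $\{s-2,s\}$. Each changes by at most $2g$ along a cobordism of genus $g$, and so has absolute value at most $2g_4(K)$ \cite[Theorem 1]{LS-s}. Define
\[
\cS(K)=\{\alpha\mid s_+^\alpha(K)=s(K;\bF_p)+2\},
\]
where $\alpha$ ranges over the operations at all primes $p$.

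\begin{atheorem}\label{thm:A}
A set $\cS$ of operations equals $\cS(K)$ for some knot $K$ if and only if it is finite and closed under taking left divisors. In that case $K$ can be chosen so that $s(K;\bF)$ has the same value $s>0$ for all fields $\bF$, and $|r_\pm^\alpha(K)|,|s_\pm^\alpha(K)|\leq s$ for all $\alpha\notin\cS$.
\end{atheorem}

Thus, at a fixed prime, the inequality $s_+^\beta\leq s_+^\alpha$ holds on all knots exactly when $\alpha$ is a left divisor of $\beta$, and non-proportional operations give different invariants. Since $\Sq^{2^k}$ is indecomposable, we may take $\cS=\{\Sq^{2^k}\}$. On the resulting knot this square gives a better bound than every Rasmussen invariant and every other operation.

\subsection*{Stable homotopy groups}
The Steenrod algebra does not exhaust the four-dimensional content of the Khovanov spectrum.

\begin{atheorem}\label{thm:B}
Let $\theta\in\pi_n^{\mathrm{st}}$ with $n\geq1$. For every sufficiently large even $s$ there is a knot $K_\theta$ with $s(K_\theta;\bF)=s$ for all fields $\bF$, such that:
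\begin{enumerate}
\item if $\theta\neq0$, then $2g_4(K_\theta)\geq s+2$;
\item if no operation detects $\theta$, then $|r_\pm^\alpha(K_\theta)|,|s_\pm^\alpha(K_\theta)|\leq s$ for all $\alpha$;
\item $K_\theta$ and $K_{\theta'}$ can be concordant only if $\theta$ and $\theta'$ generate the same ideal of $\pi_*^{\mathrm{st}}$.
\end{enumerate}
\end{atheorem}

The hypothesis of (2) holds whenever $n$ is even \cite{Adams,Liu}. For sliceness we obtain the following.

\begin{acorollary}\label{cor:C}
For every operation $\beta$ there is a knot $J$ with $s(J;\bF)=0$ for all fields $\bF$ and $s_+^\beta(J)=2$.
\end{acorollary}

Both theorems follow from Theorem \ref{thm:main}, which prescribes the bottom of the Khovanov spectrum of a knot \emph{together with the leading term of Lee's canonical class}. Its proof builds on two known ideas. The first is that the extreme Khovanov homology and spectrum of a diagram are those of the independence complex of a graph \cite{GMS,CS}; planarity restricts the graphs that occur. The second is Rozansky's observation that many full twists on an even number of strands behave like a sum of split diagrams \cite{Roz,Wil}. We use such twists to join distant parts of a diagram, which removes the restriction. Canonical classes of twisted links were studied in \cite{MMSW}, and Kegel \cite{Keg} has used full twists to realise arbitrary torsion. Our leading term is an analogue of Plamenevskaya's class \cite{Pla,LNS}.

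The method has some limits. It improves the genus bound by one, and it describes the spectrum only in a range of degrees. In Corollary \ref{cor:C} we do not control the other refinements of $J$. Throughout, the operations are those of the Lipshitz--Sarkar spectrum, and we do not compare them with the formulas of \cite{CM}.

\subsection*{Outline of the paper}
Section \ref{s:background} recalls Khovanov spectra and canonical classes, and computes the first terms of the complex of a long twist. In Section \ref{s:construction} we state the realisation theorem and construct the links, and in Section \ref{s:proof} we prove it. Theorem \ref{thm:A} and Corollary \ref{cor:C} are deduced in Section \ref{s:steenrod}, and Theorem \ref{thm:B} in Section \ref{s:stems}. Section \ref{s:examples} contains examples. A reader who accepts Theorem \ref{thm:main} can go from its statement directly to Section \ref{s:steenrod}.

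\section{Khovanov spectra and canonical classes}\label{s:background}

\subsection{Khovanov spectra}\label{ss:spectra}
We build the Khovanov complex $C(D)$ of an oriented diagram from $\bF[x]/(x^2)$, with $\deg 1=1$ and $\deg x=-1$. A resolution with $k$ one-smoothings has homological degree $k-n_-$ and quantum shift $k+n_+-2n_-$. We write $\{m\}$ for a quantum shift by $m$.

The spectrum $\cX^q(D)$ is finite, and its cellular cochain complex is $C^{*,q}(D)$. By \cite{LLS} it is a desuspension of the total cofibre of a homotopy coherent cube indexed by the resolutions. Let $V$ be a set of crossings. Taking cofibres in the other directions first, we see that $\cX^q(D)$ is the total cofibre of a cube of finite spectra indexed by the subsets of $V$. Its maps go from larger to smaller subsets and induce the saddle maps in cohomology. We denote total cofibres by $\tot$.

A finite spectrum is \emph{$m$-connected} if its homology vanishes in degrees $\leq m$. It is enough to check this over every field.

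\subsection{Canonical classes}
Replacing $x^2=0$ by $x^2=x$ gives the Bar-Natan complex $\cC(D)$ \cite{BN}. The generators of quantum degree at least $q$ span a subcomplex $\cF_q$, and $\cF_q/\cF_{q+2}=C^{*,q}(D)$. We use the following facts over an arbitrary field \cite{Ras,MTV,LS-s}.

\begin{itemize}
\item[(F1)] A cobordism from $L$ to $L'$ of Euler characteristic $\chi$, presented as a movie, gives a chain map $\cC(L)\to\cC(L')$ sending $\cF_q$ to $\cF_{q+\chi}$. The associated map on Khovanov homology is induced, up to sign, by maps of spectra $\cX^{q+\chi}(L')\to\cX^q(L)$.
\item[(F2)] An orientation $o$ gives a canonical cycle $\fs_o$ of degree $0$, which labels each circle of the oriented resolution by $x$ or $1-x$. An oriented cobordism from $(L,o)$ to $(L',o')$, all of whose components meet $L$, sends $[\fs_o]$ to a non-zero multiple of $[\fs_{o'}]$.
\item[(F3)] For a knot with orientations $o$ and $\bar o$, the classes $[\fs_o]$ and $[\fs_{\bar o}]$ form a basis of $H^0(\cC)$. Multiplication by $x$ at a base point fixes one of them and kills the other. The map $H^0(\cF_q)\to H^0(\cC)$ is surjective if and only if $q\leq s(K;\bF)-1$.
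\end{itemize}

\subsection{Leading terms}
Suppose that $\Kh^{i,q}(L;\bF)=0$ for $i\leq1$ and $q<j$. Then $\cC/\cF_j$ has no cohomology in degrees $\leq 1$, so there is a map
\[
\psi\colon H^0(\cC)\cong H^0(\cF_j)\longrightarrow\Kh^{0,j}(L;\bF),
\]
which we call the \emph{leading term}. Its kernel is the image of $H^0(\cF_{j+2})$. The same definition applies to any finite filtered complex with this vanishing property, and it is natural for filtered maps. We write $\psi_o=\psi[\fs_o]$.

\begin{df}\label{df:carry}
A \emph{marked spectrum} $(X,u)$ is a finite spectrum $X$ with cells in dimensions $\leq0$, together with a class $u\in H^0(X;\bZ)$. An oriented link $(L,o)$ \emph{carries $(X,u)$ in degree $j$} if
\begin{enumerate}
\item $\Kh^{i,q}(L;\bF)=0$ for $i\leq1$, $q<j$ and every field $\bF$;
\item there is a map $f\colon X\to\cX^j(L)$ with $1$-connected cofibre;
\item over every field, $f^*\psi_o$ and $f^*\psi_{\bar o}$ equal $u$ up to non-zero scalars.
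\end{enumerate}
\end{df}

Here $\bar o$ reverses all components. By (F1) and (F2), the definition does not depend on the diagram. By (2), the map $f^*$ is an isomorphism in degrees $\leq0$. The unknot carries $(S^0,1)$ in degree $-1$.

\subsection{Full twists on four strands}
We work in Bar-Natan's category of dotted cobordisms over a field, with two dots equal to zero \cite{BN,BN2}. Four points on a line have two crossingless matchings, the nested one and the unnested one. For matchings $a$ and $b$, let $[a|b]$ be the $(4,4)$-tangle with the caps $a$ at one end and the caps $b$ at the other. A diagram without through strands is called \emph{split}.

Let $T_N$ be the complex of $N$ left-handed full twists on four strands, two oriented each way. Each twist has eight positive and four negative crossings, whichever two strands are reversed. So $T_N$ does not depend on that choice. The following lemma is a small case of \cite{Roz,Wil}, and we include a proof.

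\begin{lemma}\label{lem:twist}
Let $1\leq R<2N-6$. Then $T_N$ is homotopy equivalent to a complex of shifted circle-free diagrams in homological degrees $\geq0$, whose terms in degrees $\leq R$ are as follows:
\begin{enumerate}
\item one term $[a|a]\{2\}$ in degree $0$ for each $a$;
\item one term $[a|b]\{3\}$ in degree $1$ for each ordered pair $a\neq b$;
\item further terms $[a|b]\{m\}$, all with $m\geq4$.
\end{enumerate}
The components of the differential from $[a|a]\{2\}$ and $[b|b]\{2\}$ to $[a|b]\{3\}$ are non-zero multiples of saddles.
\end{lemma}

\begin{proof}
Orient the strands alternately. The identity diagram is a subcomplex of $T_1$ in degree $8$. Every other resolution $\delta$ has at most two through strands and degree at least $-4$. Hence $T_N$ has a finite filtration whose quotients are the identity in degree $8N$ and complexes $T_k\otimes\delta$, for $0\leq k<N$, shifted in degree by at least $8(N-1-k)-4$. An isotopy moves the $k$ twists onto the through strands of $\delta$. After that, all resolutions are split, except possibly one in degree $2k$. So $T_N$ is equivalent to a complex whose non-split terms have degree at least $2N-6$.

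Remove circles and cancel isomorphisms as in \cite{BN2}. Every non-zero component of the differential then strictly increases the quantum shift.

Close the two ends by matchings $a$ and $b$. The twists can be undone, so the homology of this closure is that of the unlink $a\cup b$. It lies in homological degree $0$. Its lowest quantum degree is $-2$ if $a=b$ and $-1$ otherwise, and there it has dimension one.

The closure of a term has at most four circles, with equality only for $[a|b]\{m\}$. Labelling these four circles by $x$ gives an element of quantum degree $m-4$. It is a cycle, because terms with larger shift have nothing in that quantum degree. It is not a boundary if the term lies in the lowest homological degree of the complex, and so all terms have degree $\geq0$. Nor is it a boundary if $m$ is the least shift among the terms of degree $\leq R$. Hence all these shifts are at least $2$, and those equal to $2$ are as in (1). A term $[a|a]\{3\}$ would now give homology in quantum degree $-1$ for the closure $(a,a)$, so there is none.

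Let $a\neq b$. In quantum degree $-1$ and homological degrees $\leq R$, the closure $(a,b)$ has one generator from $[a|a]\{2\}$, one from $[b|b]\{2\}$, and one cycle from each copy of $[a|b]\{3\}$. Its cycles of degree $0$ are spanned by a single element $z$. The saddle from the closure $(a,b)$ to the closure $(a,a)$ acts term by term, and sends $[z]=x$ to $x\otimes x\neq0$. Therefore $z$ has a non-zero coefficient on $[a|a]\{2\}$, and likewise on $[b|b]\{2\}$. It follows that there is exactly one copy of $[a|b]\{3\}$, that it lies in degree $1$, and that both components into it are non-zero. For degree reasons they are multiples of saddles.
\end{proof}

\section{Knots from marked spectra}\label{s:construction}

\begin{theorem}\label{thm:main}
Let $(X,u)$ be a marked spectrum. For every sufficiently large odd $j$ there is a knot that carries $(X,u)$ in degree $j$.
\end{theorem}

In this section we construct an oriented link diagram $D$ from $(X,u)$. The next section shows that it carries $(X,u)$, and turns it into a knot.

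\subsection{From spectra to graphs}

\begin{lemma}\label{lem:flag}
There are a finite flag complex $Y$, a maximal simplex $\sigma$ of $Y$ of some dimension $d$, and an equivalence $X\simeq\Sigma^{-d}\Sigma^\infty|Y|$ under which $u$ is, up to sign, the class of the cochain $\sigma^*$ dual to $\sigma$.
\end{lemma}

\begin{proof}
Write $X=\Sigma^{-d}\Sigma^\infty Z$, where $d\geq3$ and $Z$ is a finite simply connected CW complex of dimension at most $d$. Represent $u$ by a cellular cochain. Wedge a new sphere $S^{d-1}$ onto the $(d-1)$-skeleton. Add $u(c)$ times this sphere to the attaching map of each $d$-cell $c$, and fill the new sphere with a $d$-cell $e$. Collapsing the closed disc $e$ is a homotopy equivalence onto $Z$. The coboundary of the cochain dual to the new sphere is $u+e^*$, so $u=-e^*$ in cohomology.

Now replace the complement of the open cell $e$ by a finite simplicial complex, and the attaching map of $e$ by a simplicial map. Triangulate the mapping cone, and let $Y$ be its barycentric subdivision, which is flag. Take for $\sigma$ a $d$-simplex containing the cone point.
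\end{proof}

Let $V$ be the vertex set of $Y$. Join two vertices by an edge when they do \emph{not} span a simplex. Then a subset $v\subset V$, possibly empty, belongs to $Y$ if and only if it contains no edge. As $\sigma$ is maximal, each vertex outside $\sigma$ has an edge to $\sigma$. Doubling such an edge where necessary, we obtain a multigraph with edge set $E$ in which
\begin{equation}\label{eq:odd}
\text{every vertex outside $\sigma$ has an odd number of edges to $\sigma$.}
\end{equation}

\subsection{Necklaces}
For each $y\in V$, draw the boundary of a thin annulus in the plane, away from the others. We call it the \emph{necklace} of $y$. A \emph{box} is a small disc containing a short section of the annulus, so four strands end on its boundary. A box has two crossingless fillings: the \emph{uncut} one, in which the two strands run through, and the \emph{cut} one, in which they turn back.

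Give the necklace one box called its \emph{site}, and one box called a \emph{port} for each edge at $y$. Fill the site with the crossing whose $0$-smoothing is cut.

A necklace with $k\geq1$ cut boxes consists of $k$ circles, and with no cut box it consists of two. So, if the site has smoothing $v_y\in\{0,1\}$ and $\ell_y$ ports are cut, the number of circles is
\begin{equation}\label{eq:circles}
\begin{cases}
1+v_y+\ell_y-2&\text{if $v_y=1$ and $\ell_y>0$,}\\
1+v_y+\ell_y&\text{otherwise.}
\end{cases}
\end{equation}

\subsection{Ribbons}
The four endpoints divide the boundary of a port into four gaps. Two opposite gaps lie inside the annulus, and the other two lie outside.

For each edge, join its two ports by a \emph{ribbon} of four parallel strands. The ribbon enters one port through an inside gap and the other through an outside gap. Within each port, its strands are joined to the four endpoints without crossings. Between the ports it follows a generic embedded path that avoids all boxes. It passes over the necklaces it meets, and entirely over or entirely under each other ribbon. Let $c$ be the number of crossings created in this way. Finally, insert $N$ left-handed full twists in each ribbon, away from those crossings. This is the diagram $D$.

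Suppose that the twists in a ribbon are replaced by $[a|b]$. The two halves of the ribbon then retract into the ports by second Reidemeister moves. Through an outside gap, the unnested matching gives the cut filling and the nested one gives the uncut filling. Through an inside gap it is the other way round. Therefore
\begin{equation}\label{eq:ends}
\text{$[a|a]$ cuts exactly one end of the edge, and $[a|b]$ with $a\neq b$ cuts both or none.}
\end{equation}
The four pairs $(a,b)$ give the four possible sets of cut ends.

\subsection{The orientation}\label{ss:orientation}
We now fix the positions of the ports and the gaps, so that $D$ has a suitable orientation $o$.

If $y\in\sigma$, orient both circles of its necklace counterclockwise. If $y\notin\sigma$, place first the site and the ports of the edges to $\sigma$. By \eqref{eq:odd} these boxes divide the necklace into an even number of stretches. Orient the stretches alternately as the boundary of the annulus and in the opposite way.

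Consider an edge from $y\notin\sigma$ to $\sigma$. At both ports the endpoints read in, in, out, out in cyclic order. The orientation is compatible with the cut filling at $y$ and with the uncut filling at the other end. These fillings come from the same matching $a$. Of the four orientations of $a$, two are non-alternating, and they are opposite to each other. So the two ends induce equal or opposite orientations on the ribbon. If they are opposite, let the ribbon enter one port through the opposite gap, which reverses the orientation induced by that end.

Consider an edge that does not meet $\sigma$. Its ports lie inside stretches, so their endpoints alternate between in and out, and both fillings are compatible with the orientation. Again the two ends induce equal or opposite orientations on the ribbon. Both necklaces have stretches of both orientations, so we can place the ports to make them equal.

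Thus $D$ is oriented, with two strands running each way in every ribbon. The sites in $\sigma$ are negative crossings and the other sites are positive.

\section{Proof}\label{s:proof}

Put
\[
j=|E|-3|\sigma|,\qquad M=|\sigma|+2,\qquad R=M+c+1,
\]
and choose $N$ with $2N-6>R$. Here $|\sigma|=d+1$, and $c$ does not depend on $N$.

\subsection{Resolving the sites}
For $v\subset V$, let $C_v$ be the subquotient of $C(D)$ in which the sites in $v$ are $1$-smoothed and the other sites are $0$-smoothed. We keep the quantum grading of $C(D)$. From the homological grading we remove the contribution $|v|-|\sigma|$ of the sites.

\begin{proposition}\label{prop:vertices}
Let $\bF$ be a field, and let $i\leq M$ and $q\leq j$. Then
\[
H^{i,q}(C_v)=\begin{cases}\bF&\text{if $(i,q)=(0,j)$ and $v\in Y$,}\\0&\text{otherwise.}\end{cases}
\]
If $w\subset v\in Y$, the saddles induce an isomorphism $H^{0,j}(C_w)\to H^{0,j}(C_v)$.
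\end{proposition}

\begin{proof}
Replace the twists in each ribbon by the complex of Lemma \ref{lem:twist}. This commutes with the saddles at the sites. A \emph{state} is a choice of one term for each edge. Filter $C_v$ by the sum of the homological degrees of these terms.

A state that contains a term of degree greater than $R$ contributes only in degrees greater than $M+1$. In any other state all terms are split, and the ribbons retract into the ports. This causes no shift in gradings, because half of the $c$ crossings are positive. What remains is a union of circles, whose homology lies in a single homological degree. So in degrees $\leq M$ the homology of $C_v$ is that of the first page of the spectral sequence.

Suppose that the term on the edge $e$ has shift $m_e$ and cuts $\ell_e$ ends. The sites contribute $|v|+|V|-3|\sigma|$ to the quantum degree. By \eqref{eq:circles}, the generator that labels all circles by $x$ has quantum degree
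\begin{equation}\label{eq:degree}
j+\sum_{e\in E}(m_e-\ell_e-1)+2\,\bigl|\{y\in v\mid \ell_y>0\}\bigr|.
\end{equation}
All other generators of the state have higher quantum degree. By Lemma \ref{lem:twist} and \eqref{eq:ends}, we have $m_e-\ell_e-1\geq0$. Equality holds exactly for the two terms $[a|a]\{2\}$ and for the term $[a|b]\{3\}$ that cuts both ends. This proves the vanishing for $q<j$.

In quantum degree $j$ we are left with the following complex $P_v$. A basis element is a choice of a non-empty set of cut ends for each edge, with no cut end at a vertex of $v$. Its degree is the number of edges with both ends cut. The differential cuts one more end in all allowed ways. Each such component is non-zero: by Lemma \ref{lem:twist} and the isotopy invariance of cobordism maps up to sign \cite{BN}, it is a non-zero multiple of the splitting $x\mapsto x\otimes x$.

If $v\notin Y$, then $v$ contains an edge and $P_v=0$. If $v\in Y$, choose a basis element $\omega$ of degree $0$. We claim that taking the coefficient of $\omega$ is a quasi-isomorphism $P_v\to\bF$. Order the edges. Any other basis element first differs from $\omega$ at some edge, and there it cuts either the other end alone or both ends. Pair the elements that differ only in this choice. Any component of the differential that leaves a pair either creates a difference at an earlier edge or cuts an end of a later edge. So the kernel of $P_v\to\bF$ has a filtration whose quotients are sums of these pairs, which are acyclic. This proves the claim.

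Finally, let $w\subset v\in Y$. The same $\omega$ is a basis element of $P_w$. In the state $\omega$, the saddle at each site of $v\smallsetminus w$ splits a circle. The saddles preserve states, so they preserve the coefficient of $\omega$ up to sign.
\end{proof}

\subsection{The spectrum}\label{ss:zigzag}
In $C(D)$ the complex $C_v$ is shifted by $|v|-|\sigma|\geq-|\sigma|$. Hence Proposition \ref{prop:vertices} gives condition (1) of Definition \ref{df:carry}.

For condition (2), write $\cX^j(D)=\Sigma^{-|\sigma|}\tot Z$ as in Section \ref{ss:spectra}, where $Z_v$ has cohomology $H^{*,j}(C_v)$. Proposition \ref{prop:vertices} holds over every field, so:
\begin{itemize}
\item by the Hurewicz theorem, there is a map $S^0\to Z_\emptyset$ with $M$-connected cofibre;
\item if $v\in Y$, the map $Z_v\to Z_\emptyset$ has $M$-connected cofibre;
\item if $v\notin Y$, then $Z_v$ is $M$-connected.
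\end{itemize}
The vertex $\emptyset$ is terminal in the cube. For $v\in Y$ we may therefore form, functorially, the homotopy pullback $Z'_v=Z_v\times_{Z_\emptyset}S^0$. Put $Z''_v=S^0$ for $v\in Y$, with identity maps. No arrow of the cube leads from a vertex in $Y$ to a vertex outside $Y$. So extending $Z'$ and $Z''$ by zero gives maps of cubes
\[
Z\longleftarrow Z'\longrightarrow Z'',
\]
with $M$-connected cofibre at every vertex.

The total cofibre of $Z''$ is the cofibre of $\Sigma^\infty|Y|_+\to S^0$, that is, $\Sigma\Sigma^\infty|Y|$. After desuspending $|\sigma|$ times, Lemma \ref{lem:flag} gives maps with $2$-connected cofibres
\begin{equation}\label{eq:zigzag}
\cX^j(D)\longleftarrow\Sigma^{-|\sigma|}\tot Z'\longrightarrow X .
\end{equation}
Since $X$ has cells in dimensions $\leq0$, the second map has a section. Composing it with the first gives a map $f\colon X\to\cX^j(D)$ with $1$-connected cofibre.

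\subsection{The canonical class}
Let $\cC_{\geq\sigma}\subset\cC(D)$ be the subcomplex in which all sites of $\sigma$ are $1$-smoothed. Let $\cC_\sigma$ be its quotient in which the other sites are $0$-smoothed. Write $C_{\geq\sigma}$ and $C_\sigma$ for the associated graded complexes.

No set strictly containing $\sigma$ belongs to $Y$. By Proposition \ref{prop:vertices}, leading terms in degree $j$ are defined for both complexes, and
\[
H^{0,j}(C_{\geq\sigma})\cong H^{0,j}(C_\sigma)\cong\bF .
\]
The maps \eqref{eq:zigzag} come from maps of cubes, so they are compatible with passing to the vertices that contain $\sigma$. Hence the composite
\[
H^{0,j}(C_{\geq\sigma})\longrightarrow\Kh^{0,j}(D;\bF)\xrightarrow{\ f^*\ }H^0(X;\bF)
\]
sends a generator to $\sigma^*=\pm u$, up to a non-zero scalar.

By Section \ref{ss:orientation}, the oriented smoothing of the sites is $\sigma$. So $\fs_o$ lies in $\cC_{\geq\sigma}$, and it projects to the canonical cycle of the oriented link $L_\sigma$ obtained by this smoothing. To prove condition (3), it is enough to show that this cycle has non-zero leading term in $\cC_\sigma=\cC(L_\sigma)\{|V|-2|\sigma|\}$.

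Choose a basis element $\omega$ of degree $0$ in $P_\sigma$. On each ribbon it is a diagram $[a|a]$, and by Section \ref{ss:orientation} the matching $a$ is compatible with the orientation. Two oriented saddles next to the twists create $[a|a]$, and then the twists can be undone. This gives an oriented cobordism with $\chi=-2|E|$ from $L_\sigma$ to a crossingless diagram, which has $k=|V|+|\sigma|+|E|$ circles by \eqref{eq:circles}.

If the leading term vanished, the canonical class of $L_\sigma$ would be represented in $\cF_{j+2-|V|+2|\sigma|}$. By (F1) and (F2), the canonical class of the crossingless diagram would be represented in
\[
\cF_{j+2-|V|+2|\sigma|-2|E|}=\cF_{2-k}.
\]
This is false, because that complex has no differential and its canonical cycle contains $\pm x^{\otimes k}$. The same argument applies to $\bar o$. So $D$ carries $(X,u)$ in degree $j$.

\subsection{From links to knots}

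\begin{lemma}\label{lem:band}
Suppose that $L$ carries $(X,u)$ in degree $j$. Attach an oriented band to $L$, and let $L_m$ be the result of adding $m$ left-handed full twists to the band. For large $m$, the link $L_m$ carries $(X,u)$ in degree $j+1$.
\end{lemma}

\begin{proof}
The twists consist of $2m$ positive crossings, and the $0$-smoothing of any of them cuts the band. If we $1$-smooth the first $k$ and $0$-smooth the next, we obtain a diagram of $L$ with bigrading shifted by $(k,2k+1)$. If we $1$-smooth them all, we obtain $L_0$ shifted by $(2m,4m)$. These are the quotients of a filtration of $C(L_m)$.

For large $m$, the last quotient has no homology in quantum degrees $\leq j+1$. By condition (1) for $L$, the quotients with $k\geq1$ have no homology in bidegrees $(i,q)$ with $i\leq2$ and $q\leq j+1$. This gives condition (1) for $L_m$. It also shows that the inclusion $\cX^j(L)\to\cX^{j+1}(L_m)$, dual to the projection onto the quotient with $k=0$, has $2$-connected cofibre. This gives condition (2). On Bar-Natan complexes the same projection sends $\fs_o$ to $\fs_o$ and $\fs_{\bar o}$ to $\fs_{\bar o}$, which gives condition (3).
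\end{proof}

Apply the lemma to bands that join different components of $D$ until a knot is obtained. Two further bands, one splitting and one merging, give a knot again and raise the degree by $2$. This proves Theorem \ref{thm:main}.\qed

\section{Steenrod operations}\label{s:steenrod}

\begin{proposition}\label{prop:s}
Suppose that a knot $K$ carries $(X,u)$ in degree $j$, and that $u\neq0$ in $H^0(X;\bF)$. Then $s(K;\bF)=j+1$. If $\bF=\bF_p$ and $\alpha$ is a mod $p$ operation, then
\[
s_+^\alpha(K)=\begin{cases}j+3&\text{if $u\in\alpha H^*(X;\bF_p)$,}\\ j+1&\text{otherwise.}\end{cases}
\]
In the second case $r_+^\alpha(K)=j+1$ as well.
\end{proposition}

\begin{proof}
The map $H^0(\cF_j)\to H^0(\cC)$ is an isomorphism. The map from $H^0(\cF_{j+2})$ is not surjective, because $\psi_o\neq0$. So $s(K;\bF)=j+1$ by (F3).

It follows that $s_+^\alpha(K)=j+3$ if and only if $W_j=H^0(\cC)$, that is, if and only if $\im\psi\subset\im\alpha$. The map $f^*$ commutes with $\alpha$, is an isomorphism in degrees $\leq0$, and takes $\im\psi$ to the line spanned by $u$. This gives the formula.

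Suppose now that $r_+^\alpha(K)=j+3$. Then there is $z\in H^0(\cF_{j+2})$ with $\iota z\neq0$ and $\pi z=\alpha(z')$ for some $z'$. The class $\iota z$ lies in $\ker\psi$, while $\psi_o$ and $\psi_{\bar o}$ are non-zero. So both coordinates of $\iota z$ in the canonical basis are non-zero. By (F3), $x\cdot\iota z$ is a non-zero multiple of a canonical class, and its leading term is $x\cdot\alpha(z')$. Multiplication by $x$ is given by merging with a split unknot labelled $x$, so it commutes with $\alpha$ by (F1). Hence $\psi_o\in\im\alpha$, and we are in the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\beta=\alpha\gamma$, then $\im\beta\subset\im\alpha$ and $s_+^\beta\leq s_+^\alpha$. So $\cS(K)$ is closed under taking left divisors. If $\alpha$ acts as zero, then $W_q$ is the image of $H^0(\cF_{q+2})$, and $s_+^\alpha=s$. Only finitely many operations act non-trivially on a given finite spectrum, so $\cS(K)$ is finite.

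Conversely, let $\cS$ be finite and closed under taking left divisors. Let $\beta\in\cS$ be a mod $p$ operation of degree $n$. Choose a CW structure of finite type on $\Sigma^{-n}H\bF_p$, and let $B$ be its $0$-skeleton, with fundamental class $b\in H^{-n}(B;\bF_p)$. The map $\gamma\mapsto\gamma b$ from the Steenrod algebra to $H^*(B;\bF_p)$ is bijective in negative degrees of $B$ and injective in degree $0$. So $\beta b\neq0$, and $\beta b\in\im\alpha$ if and only if $\alpha$ is a left divisor of $\beta$.

As $B$ has no cells of positive dimension, $\beta b$ is the reduction of a class given by a map $B\to S^0$. Let $X_\beta=B\vee S^0$. Let $u_\beta\colon X_\beta\to S^0$ be this map on $B$, and the map of degree $p$ on $S^0$. The class $u_\beta$ is non-zero over every field. At a prime other than $p$, its component on $S^0$ is non-zero, so it is in the image of no operation. Thus, at all primes, $u_\beta\in\im\alpha$ if and only if $\alpha$ is a left divisor of $\beta$.

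Let $X$ be the homotopy fibre product of the $X_\beta$ over $S^0$, and let $u$ be the class of its map to $S^0$. It is the fibre of a map
\[
S^0\vee\bigvee_{\beta\in\cS}X_\beta\longrightarrow\bigvee_{\beta\in\cS}S^0,
\]
so $(X,u)$ is a marked spectrum. Over any field, its cohomology is the sum of the $H^*(X_\beta)$ with all the classes $u_\beta$ identified with $u$. (If $\cS$ is empty, $X=S^0$.) In particular $u\neq0$.

An equation $u=\alpha(\sum z_\beta)$ means that $\alpha z_\beta=\lambda_\beta u_\beta$ for scalars with $\sum\lambda_\beta=1$. Hence $u\in\im\alpha$ if and only if $\alpha$ is a left divisor of some $\beta\in\cS$, that is, if and only if $\alpha\in\cS$.

By Theorem \ref{thm:main}, some knot $K$ carries $(X,u)$ in a degree $j\geq1$. Put $s=j+1$. Proposition \ref{prop:s} gives $s(K;\bF)=s$ for all $\bF$ and $\cS(K)=\cS$. For $\alpha\notin\cS$ it gives $r_+^\alpha=s_+^\alpha=s$, and the other two invariants lie in $\{s-2,s\}$.
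\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Apply Theorem \ref{thm:A} to the set of left divisors of $\beta$. Let $J$ be the connected sum of the resulting knot $K$ with the mirror of the torus knot $T(2,s+1)$. By additivity, $s(J;\bF)=0$ for all $\bF$. There is a cobordism of genus $s/2$ from $K$ to $J$. So $s_+^\beta(J)\geq s_+^\beta(K)-s=2$, which is the largest possible value.
\end{proof}

\section{Stable homotopy groups}\label{s:stems}

\begin{proposition}\label{prop:cobordism}
Suppose that the knots $K$ and $K'$ carry $(X,u)$ and $(X',u')$ in degrees $j\geq j'$, and that they are joined by a connected cobordism of genus $(j-j')/2$. Then there is a map $h\colon X'\to X$ such that, over every field, $h^*u$ equals $u'$ up to a non-zero scalar.
\end{proposition}

\begin{proof}
By (F1), the cobordism gives a map $\cX^{j'}(K')\to\cX^j(K)$. By (F2) and the naturality of leading terms, it pulls $\psi_o$ back to $\psi_{o'}$, up to a non-zero scalar. Restrict it along $f'\colon X'\to\cX^{j'}(K')$. The result lifts through $f$, because $X'$ has cells in dimensions $\leq0$ and the cofibre of $f$ is $1$-connected.
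\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $X_\theta=S^{-n-1}\cup_\theta e^0$, and let $u$ generate $H^0(X_\theta;\bZ)=\bZ$. Let $K_\theta$ carry $(X_\theta,u)$ in degree $s-1\geq1$. Proposition \ref{prop:s} gives $s(K_\theta;\bF)=s$ for all $\bF$. It also gives (2), since an operation detects $\theta$ exactly when its image contains $u$.

If $2g_4(K_\theta)\leq s$, there is a cobordism of genus $s/2$ from $K_\theta$ to the unknot. Proposition \ref{prop:cobordism} gives a map $S^0\to X_\theta$ whose degree on the top cell is non-zero modulo every prime. This degree is $\pm1$, so the top cell splits off and $\theta=0$. This proves (1).

If $K_\theta$ and $K_{\theta'}$ are concordant, they have the same Rasmussen invariant. In the same way we obtain a map $X_{\theta'}\to X_\theta$ of degree $\pm1$ on the top cell. Make it cellular, and let $\gamma\in\pi_*^{\mathrm{st}}$ be its restriction to the bottom cell. Then $\theta=\pm\gamma\theta'$. Reversing the concordance proves (3).
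\end{proof}

\section{Examples}\label{s:examples}

\begin{example}
We test the gradings of Section \ref{s:proof} on a small graph. Take the star with three edges, and let $\sigma$ be its set of leaves. Then $Y$ is the disjoint union of a $2$-simplex and a point, so $\Sigma^{-2}\Sigma^\infty|Y|=S^{-2}$ and $j=3-9=-6$. The necklace of each leaf is a tangle with one crossing, which can be pulled through its ribbon into the central necklace. We obtain a closed twist region with three negative crossings and one positive crossing, that is, the negative Hopf link. Its lowest Khovanov group is indeed $\bZ$ in bidegree $(-2,-6)$.
\end{example}

\begin{example}
There are three mod $2$ operations of degree three. Since $\Sq^3=\Sq^1\Sq^2$, it belongs to $\cS(K)$ only if $\Sq^1$ does. Similarly, $\Sq^2\Sq^1$ belongs to $\cS(K)$ only if $\Sq^2$ does. Their sum, the Milnor primitive $Q_1$, has no left divisor other than itself. By Theorem \ref{thm:A} there is a knot on which $Q_1$ improves Rasmussen's bound, although $\Sq^1$, $\Sq^2$, $\Sq^3$ and $\Sq^2\Sq^1$ do not.
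\end{example}

\begin{example}
Take $\theta=\eta^2\in\pi_2^{\mathrm{st}}$. In quantum degree $s-1$ and non-positive homological degrees, the Khovanov homology of $K_\theta$ consists of one copy of $\bZ$ in degree $-3$ and one in degree $0$. No operation connects them, and none of the invariants $r_\pm^\alpha$, $s_\pm^\alpha$ excludes a surface of genus $s/2$ in the four-ball. Nevertheless there is no such surface, because it would give a null-homotopy of $\eta^2$.
\end{example}

\end{document}
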